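\documentclass[12pt]{amsart}
\usepackage{parskip,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\dOrb}{\partial Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Transfer of orbital integrals and intersection numbers]{Transfer of orbital integrals and intersection numbers for inner forms of $\GL_{2n}$}
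\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the intersection number of two quadratic cycles on Drinfeld's half space for $\GL_{2n}$, for every $n$, and show that it is the derivative of the Guo-Jacquet orbital integral of an explicit Deligne-Lusztig function. We deduce the existence form of the arithmetic transfer conjecture of Li and Mihatsch for the division algebras of invariant $1/2n$ and $(n+1)/2n$. This was known for $n\leq 2$. We also decide their fundamental lemma conjecture for every central simple algebra: it fails outside the three cases in which it has been proved. The explicit form of their arithmetic transfer conjecture fails as well.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a $p$-adic field, $E/F$ the unramified quadratic extension, and $D\supset E$ a central simple $F$-algebra of degree $2n$. Let $C$ be the centralizer of $E$ in $D$. The Guo-Jacquet relative trace formula compares orbital integrals for $(G,H)=(D^\times,C^\times)$ with orbital integrals $\Orb(\gamma,f',s)$ for
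$$(G',H')=(\GL_{2n}(F),\ \GL_n(F)\times\GL_n(F)).$$
Its arithmetic version compares their derivatives $\dOrb(\gamma,f')$ at $s=0$ with intersection numbers $\Int(g)$ of cycles $\mc M_C$ and $g\mc M_C$ in a Rapoport-Zink space $\mc M_D$. These numbers are local terms in a conjectural Gross-Zagier formula in higher dimension. If $D$ is not split then $\mc M_D$ has bad reduction. The main example is $\inv(D)=1/2n$, where $\mc M_D$ is Drinfeld's half space.

Let $f_D=1_{\Oh_D^\times}$. Li and Mihatsch \cite{LM} attach to $D$ a parahoric subgroup of $G'$, and a function $f'_D$ which is its characteristic function up to scaling and translation by $H'$. Put $\Int(\gamma)=\Int(g)$ if $\gamma$ matches some $g$ for which $\Int(g)$ is defined, and $\Int(\gamma)=0$ otherwise. They make three conjectures \cite[\S\S1.3--1.4]{LM}, in which $\gamma$ runs over the regular semisimple elements.

(FL) The function $f'_D$ is a transfer of $f_D$.

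(AT) Some transfer $f'$ of $f_D$ satisfies $\dOrb(\gamma,f')=2\Int(\gamma)\log q$.

(Explicit AT) Some $f'_{\rm corr}\in C_c^\infty(G')$ satisfies
$$\dOrb(\gamma,f'_D)+\Orb(\gamma,f'_{\rm corr})=2\Int(\gamma)\log q.$$

Let $\ell$ be the order of $D$ in the Brauer group. Conjecture (FL) is due to Guo \cite{Guo} for $\ell=1$ and to Hultberg and Mihatsch \cite{HM} for $\ell=2$, who prove it in those cases. For $\ell\leq2$, arithmetic transfer reduces to the linear arithmetic fundamental lemma \cite{HM}. For $\ell\geq3$, the only known case is that of division algebras of degree $4$. There Li and Mihatsch prove all three conjectures by determining the curves and embedded points which make up the intersection.

Our starting point is Cohen's treatment \cite[\S8.2]{Cohen} of the same question for ordinary orbital integrals. He notes that the unit function of a division algebra is not matched by the characteristic function of an Iwahori subgroup. It is matched by the Deligne-Lusztig function of the Coxeter torus, as Kazhdan and Varshavsky \cite{KV} had shown for large $p$. Cohen proves this for all $p$ by identifying that function, up to orbital integrals, with Kottwitz's Euler-Poincar\'e function \cite{Kott}. We carry this idea over to the relative and arithmetic setting.

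A regular semisimple element has an invariant polynomial $P\in F[T]$ of degree $n$; see section \ref{notation}. Put $r(P)=v(P(0))$, and call $P$ \emph{small} if all its roots have positive valuation. Let $\kappa(P)$ be the residue degree of $F[T]/(P)$ if $P$ is irreducible and small, and let $\kappa(P)=0$ otherwise. Thus $\kappa$ is the orbital integral of an Euler-Poincar\'e function. Our first result shows that the same function governs intersections on Drinfeld's half space.

\begin{theorem}\label{thmA}
Let $\inv(D)=1/2n$, and let $g\in\GL_{2n}(F)$ be regular semisimple with invariant $P$. Then
$$\Int(g)=\tfrac12\,\kappa(P)\,r(P).$$
\end{theorem}

This is Theorem \ref{drinfeld} below. The proof does not decompose the intersection, which may have dimension $n-1$. We write it as the zero scheme of a section of a vector bundle on a proper formal scheme, and compare that bundle with one which has a nowhere vanishing section.

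Next we define the test function. Let $K=\GL_n(\Oh_F)$. If $X\in M_n(\Oh_F)$ has nilpotent reduction, with kernel of dimension $k$, put $\varepsilon(X)=\prod_{i=1}^{k-1}(1-q^i)$. Put $\varepsilon(X)=0$ for all other $X\in M_n(F)$. For $x\in G'$ with $n\times n$ blocks $x_{ij}$, let
\begin{equation}\label{fDL}
f^{DL}(x)=\tfrac12\,1_K(x_{11})\,1_K(x_{22})\,\bigl(1_K(x_{21})-1_K(x_{12})\bigr)\,\varepsilon(x_{11}^{-1}x_{12}x_{22}^{-1}x_{21}).
\end{equation}

\begin{theorem}\label{thmB}
Let $D$ be a division algebra of degree $2n$.

a) The function $f^{DL}$ is a transfer of $f_D$.

b) If $\inv(D)=1/2n$, then \textup{(AT)} holds with $f'=f^{DL}$.

c) If $\inv(D)=(n+1)/2n$, so that $n$ is even, then \textup{(AT)} holds.
\end{theorem}

These are Proposition \ref{transfer}, Corollary \ref{ATdrinfeld} and Theorem \ref{ATsecond}. Parts b) and c) cover all division algebras for which $\mc M_C$ is Drinfeld's half space over $E$. For $n=2$ they are the two algebras treated in \cite{LM}.

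The Deligne-Lusztig function cannot in general be replaced by the characteristic function of a parahoric subgroup.

\begin{theorem}\label{thmC}
Conjecture \textup{(FL)} holds if and only if $\ell\leq 2$ or $D$ is a division algebra of degree $4$. Conjecture \textup{(Explicit AT)} fails for the algebras in Theorem \ref{thmB} b) and c) whenever $n\geq3$.
\end{theorem}

The ``if'' direction consists of the known cases above. The rest is proved in Theorems \ref{FLfails} and \ref{ATfails}. The first of these excludes every parahoric subgroup compatible with $H'$, and not only the one chosen in \cite{LM}.

There is no restriction on $p$. We do not prove (AT) for other Hasse invariants, and we do not give an explicit replacement for $f'_D$ when $D$ is not a division algebra.

\section{Notation}\label{notation}

We write $\Oh_F$, $\varpi$, $v$ and $q$ for the valuation ring, a uniformizer, the valuation and the residue cardinality of $F$, and $\eta=(-1)^{v}$. Let $\breve F\supset E$ be the completed maximal unramified extension of $F$. The maximal order $\Oh_D$ is chosen so that $\Oh_C=\Oh_D\cap C$ is maximal in $C$. We recall the following from \cite[\S1]{Guo} and \cite[\S\S1--2]{LM}, letting all groups act on the left.

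An invertible element of a central simple algebra of degree $2n$ containing $E$ decomposes as $g=g_++g_-$, with $g_+$ linear and $g_-$ antilinear over $E$. If $g_+$ is invertible, put $z=g_+^{-1}g_-$. The reduced characteristic polynomial of $z^2$ is the square of a monic polynomial $P$, the \emph{invariant} of $g$. For $x\in G'$, the invariant is the characteristic polynomial of $w(x)=x_{11}^{-1}x_{12}x_{22}^{-1}x_{21}$.

An element is \emph{regular semisimple} if $P$ is defined and separable and $P(0)\neq0$. Its double coset is then determined by $P$, and its stabilizer is $L^\times$, where $L=F[T]/(P)$. Two such elements \emph{match} if their invariants agree. We always represent a double coset by an element $1+z$; in $G'$ we take $z=\left(\begin{smallmatrix}0&w\\1&0\end{smallmatrix}\right)$. We write $\Gamma\subset L^\times$ for the group generated by uniformizers of the field factors of $L$.

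Haar measures on $H$, $H'$ and $L^\times$ give volume $1$ to maximal compact subgroups. The transfer factor is
$$\omega(x,s)=\eta(\det x_{21}x_{22}^{-1})\,|\det x_{12}^{-1}x_{21}|^s,$$
and the orbital integrals are
\begin{align*}
\Orb(\gamma,f',s)&=\int_{L^\times\backslash H'\times H'}f'(h_1^{-1}\gamma h_2)\,\omega(h_1^{-1}\gamma h_2,s)\,dh_1dh_2,\\
\Orb(g,f)&=\int_{L^\times\backslash H\times H}f(h_1^{-1}gh_2)\,dh_1dh_2 .
\end{align*}
We omit $s$ when it is $0$. We call $f'$ a \emph{transfer} of $f$ if $\Orb(\gamma,f')=\Orb(g,f)$ for matching elements, and $\Orb(\gamma,f')=0$ when $\gamma$ matches no element of $G$.

The formal schemes $\mc M_C\subset\mc M_D$ over $\Oh_{\breve F}$ are regular, of dimensions $n$ and $2n$. They depend on an isogeny class $b$, and carry actions of inner forms $H_b\subset G_b$ of $H\subset G$ when $b$ is basic. When $\inv(C)=1/n$, which is the only case in which we use them, $b$ is unique and basic. For regular semisimple $g=1+z\in G_b$, the quotient $\Gamma\backslash(\mc M_C\cap g\mc M_C)$ is a proper scheme with empty generic fiber, and
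$$\Int(g)=\chi\bigl(\Gamma\backslash\mc M_D,\ \Oh_{\mc M_C}\otimes^{\mathbb L}\Oh_{g\mc M_C}\bigr).$$
Here $\chi$ is the alternating sum of the lengths of the cohomology groups.

\section{Explicit Matching Functions for Division Algebras}

\subsection{Euler-Poincar\'e functions}

Let $X\in M_n(\Oh_F)$ have nilpotent reduction $\bar X$. Then $\varepsilon(X)$ is Green's value at $1+\bar X$ of the Deligne-Lusztig function attached to the cycle $(12\cdots n)$. Cohen's formula for that function \cite[\S8.2]{Cohen} reads
\begin{equation}\label{cohen}
\varepsilon(X)=n\sum_{N=1}^n\frac{(-1)^{N-1}}{N}\,\#\{\bar X\text{-stable flags }0=V_0\subsetneq\cdots\subsetneq V_N=\FF_q^n\}.
\end{equation}
The next lemma is his matching statement, applied to $1+w$. We recall Kottwitz's argument in order to fix the normalization.

\begin{lemma}\label{EP}
Let $w\in M_n(F)$ have separable characteristic polynomial $P$. Then
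$$\sum_{h\in\Gamma\backslash\GL_n(F)/K}\varepsilon(h^{-1}wh)=\kappa(P).$$
\end{lemma}

\begin{proof}
We may assume that $P$ is small. The $w$-stable lattices then span a nonempty convex, hence contractible, subcomplex $\mc B$ of the building of ${\rm PGL}_n(F)$. A lattice with a stable flag of length $N$ is, up to homothety, an $(N-1)$-simplex of $\mc B$ with a marked vertex.

If $L$ is a field with ramification index $e$, then $\mc B$ is finite, and \eqref{cohen} shows that the sum is $(n/e)\chi(\mc B)=\kappa(P)$. Otherwise the sum is a multiple of the Euler characteristic of the quotient of $\mc B$ by a nonzero free abelian group acting freely and cocompactly. This quotient has the homotopy type of a torus, so the sum is $0$.
\end{proof}

\subsection{The orbital integrals of $f^{DL}$}

\begin{proposition}\label{transfer}
Let $\gamma\in G'$ be regular semisimple with invariant $P$, and put $r=r(P)$. Then
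\begin{equation}\label{orbDL}
\Orb(\gamma,f^{DL},s)=\tfrac12\,\kappa(P)\bigl(q^{rs}-(-1)^rq^{-rs}\bigr).
\end{equation}
If $D$ is a division algebra, then $f^{DL}$ is a transfer of $f_D$.
\end{proposition}

\begin{proof}
The integral is a sum over $\Gamma$-orbits of quadruples of lattices in $F^n$. In each of the two terms of \eqref{fDL}, three of the blocks are isomorphisms of lattices. So one lattice determines the others, and Lemma \ref{EP} applies. On the support of the first term $\omega=q^{rs}$, and on that of the second $\omega=(-1)^rq^{-rs}$. This proves \eqref{orbDL}.

Let $D$ be a division algebra, with normalized valuation $v_D$. Then $v_D(C^\times)=2\Z$, and nonzero antilinear elements have odd valuation. So the invariant of a regular semisimple $g\in G$ is irreducible, and $r=v_D(z)$ is odd. Conversely, suppose that $P$ is irreducible and $r$ is odd. Then the cyclic algebra $(E\otimes L/L,T)$ is a quaternion division algebra over $L$. It is therefore the centralizer of a copy of $L$ in $D$, and $P$ comes from $G$ by the Skolem-Noether theorem.

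Finally, $HgH$ meets $\Oh_D^\times$ exactly when $v_D(g)$ is even, that is, when $P$ is small. In that case $\Orb(g,f_D)=[2\Z:v_D(L^\times)]=\kappa(P)$. This agrees with \eqref{orbDL} at $s=0$.
\end{proof}

\section{Intersection Numbers on Drinfeld's Half Space}\label{secdrinfeld}

\subsection{Mustafin's formal schemes}

Let $W=E^n$. A nonempty set $S$ of $\Oh_E$-lattices in $W$ is \emph{convex} if it is closed under sums, intersections and homotheties. A \emph{chain} is a strictly decreasing sequence $\Delta=(\Lambda_i)_{i\in\Z}$ of lattices which is closed under homotheties, taken up to shift of the index.

To a convex set $S$, Mustafin \cite{Mus} attaches a flat $\varpi$-adic formal scheme $X_S$, which we take over $\Oh_{\breve F}$. We write $\Oh$ for structure sheaves. On $X_S$ there is an invertible $\Oh[1/\varpi]$-module $\Oh(1)$, with an $E$-linear map $\phi:W\to\Oh(1)$. Let $\mc L_\Lambda$ be the $\Oh$-span of $\phi(\Lambda)$. We use the following properties.

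1) $X_S$ is covered by open charts indexed by the chains $\Delta\subset S$. The chart of $\Delta$ is the universal flat formal scheme on which each $\mc L_i=\mc L_{\Lambda_i}$ is invertible and
\begin{equation}\label{chart}
\mc L_\Lambda=\mc L_i\quad\text{whenever }\Lambda\in S,\ \Lambda\subset\Lambda_i,\ \Lambda\not\subset\Lambda_{i+1}.
\end{equation}
A closed point $x$ lies in the chart of a unique chain $\Delta(x)$ with $\mc L_{i+1}\subset\mf m_x\mc L_i$ for all $i$.

2) The irreducible components of the special fiber are the projective varieties $Y_\Lambda=\{x:\Lambda\in\Delta(x)\}$, for $\Lambda\in S/\varpi^\Z$. If $S/\varpi^\Z$ is finite, then $X_S$ is the completion of a projective model of $\PP^{n-1}$.

When $S$ contains all lattices, $X_S$ is Drinfeld's half space $\Omega_E$. Condition \eqref{chart} then says that $\phi(e)$ generates $\mc L_i$ for every $e\in\Lambda_i\setminus\Lambda_{i+1}$. For general $S$, the charts of $\Omega_E$ with $\Delta\subset S$ form an open subset of $X_S$. Regarding $W$ as an $F$-vector space, we obtain in the same way $\Omega_F$, with its $F$-linear map $\Phi$.

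\begin{definition}
Let $\mc A$, respectively $\mc N$, be the sheaf on $X_S$ of $E$-linear, respectively antilinear, maps $\psi:W\to\Oh(1)$ such that $\psi(\Lambda)\subset\mc L_\Lambda$ for all $\Lambda\in S$.
\end{definition}

By \eqref{chart}, on the chart of $\Delta$ it suffices to impose these conditions for the $\Lambda_i$. Choose a basis $e_1,\ldots,e_n$ of $W$ which splits $\Delta$, with $e_j\in\Lambda_{i(j)}\setminus\Lambda_{i(j)+1}$. Evaluation on this basis gives isomorphisms
\begin{equation}\label{split}
\mc A\cong\bigoplus_j\mc L_{i(j)},\qquad\mc N\cong\bigoplus_j\mc L_{i(j)}
\end{equation}
on the chart. So both sheaves are vector bundles of rank $n$, and they do not depend on $S$ over the common open subsets. The map $\phi$ is a nowhere vanishing section of $\mc A$.

\subsection{The intersection as a zero scheme}

Let $\inv(D)=1/2n$. By Drinfeld's theorem and his basic construction (\cite[\S\S2--3]{Dr}, \cite[Theorem 3.72]{RZ}), we have $G_b=\GL_F(W)$, $H_b=\GL_E(W)$, and
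$$\mc M_C=\Omega_E\times2\Z\ \subset\ \Omega_F\times\Z=\mc M_D.$$
The embedding regards $\phi$ as an $F$-linear map. An element $g$ acts by $\Phi\mapsto\Phi\circ g^{-1}$, and translates $\Z$ by $v(\det g)$.

Let $g=1+z$ be regular semisimple with invariant $P$. If $P$ is small, let $S$ be the set of $z$-stable $\Oh_E$-lattices. It is convex. It is finite modulo $\Gamma$, by the Jordan-Zassenhaus theorem for the order $\Oh_E[z]$. The map $\phi\circ z$ is a global section of $\mc N$ on $X_S$.

\begin{lemma}\label{zero}
If $P$ is not small, then $\mc M_C\cap g\mc M_C$ is empty. If $P$ is small, then $g$ preserves each copy of $\Omega_F$, and the homology sheaves of $\Oh_{\Omega_E}\otimes^{\mathbb L}\Oh_{g\Omega_E}$ are $L^\times$-equivariantly isomorphic to the Koszul homology sheaves of $\phi\circ z$ on $X_S$.
\end{lemma}

\begin{proof}
The charts of $\Omega_F$ attached to chains of $\Oh_E$-lattices form an open neighborhood of $\Omega_E$. Define $\mc N$ there by the same formula, with $\Phi$ in place of $\phi$. Write $\Oh_E=\Oh_F[\zeta]$. The antilinear part of $\Phi$,
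$$\Phi^-(e)=\frac{\Phi(\zeta e)-\zeta\Phi(e)}{\bar\zeta-\zeta},$$
is a section of $\mc N$. The ratios $\Phi(\zeta e_j)/\Phi(e_j)$ are among the standard coordinates on a chart, and $\Omega_E$ is obtained by setting them equal to $\zeta$. Hence the Koszul complex of $\Phi^-$ resolves $\Oh_{\Omega_E}$.

Pull this complex back along $g^{-1}:\Omega_E\to\Omega_F$, so that $\Phi=\phi+\phi\circ z$ and $\Phi^-=\phi\circ z$. If a closed point $x$ lies in the intersection, then $\phi(ze)\in\mf m_x\Phi(e)$ for all $e\in W$. Equivalently,
\begin{equation}\label{locus}
\phi(ze)\in\mf m_x\,\phi(e)\quad\text{for all }e\in W.
\end{equation}
Conversely, if \eqref{locus} holds, then $\Phi(e)/\phi(e)$ is a unit at $x$ for all $e\neq0$. Thus $g^{-1}x$ lies in the chart of $\Delta(x)$, the pullback of $\mc N$ is $\mc N$ near $x$, and $x$ lies in the intersection.

Condition \eqref{locus} implies $z\Lambda_i\subset\Lambda_{i+1}$ for the chain $\Delta(x)$. So it forces $P$ to be small and $\Delta(x)\subset S$. If $P$ is small, then $\det g=P(1)$ is a unit.

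It remains to see that $\phi\circ z$ has no further zeros on $X_S$. Let $x$ be a zero, with $\Delta(x)=(\Lambda_i)$. The lattice
$$\{e\in\Lambda_i:\phi(e)\in\mf m_x\mc L_i\}$$
contains $\Lambda_{i+1}$ and $z\Lambda_i$. It is therefore $z$-stable, and \eqref{chart} shows that it equals $\Lambda_{i+1}$. Hence $x$ lies in a chart of $\Omega_E$ and satisfies \eqref{locus}.
\end{proof}

\subsection{Changing the bundle}

Let $X$ be a flat $\varpi$-adic formal scheme, locally of finite type over $\Oh_{\breve F}$. Suppose that two vector bundles $\mc F,\mc F'$ are identified after inverting $\varpi$, and agree outside a closed subset which is proper over the residue field. Put
$$[\mc F':\mc F]=\chi(\mc F'/\mc F\cap\mc F')-\chi(\mc F/\mc F\cap\mc F').$$
For an identification $\theta:\mc E[1/\varpi]\to\mc E'[1/\varpi]$ of this kind, put
$$\beta(\theta)=\sum_i(-1)^i\,[\textstyle\bigwedge^i\mc E'^\vee:\bigwedge^i\mc E^\vee].$$
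This is a numerical version of the nonarchimedean Bott-Chern classes of Bloch, Gillet and Soul\'e \cite{BGS}. If the zero scheme of a section $t$ is a proper scheme, we write $\chi(t)$ for the Euler characteristic of its Koszul complex.

\begin{lemma}\label{BC}
a) If $t$ and $t'=\theta(t)$ are such sections of $\mc E$ and $\mc E'$, then $\chi(t')-\chi(t)=\beta(\theta)$.

b) $\beta$ is additive under composition.

c) If $\theta$ matches filtrations of $\mc E$ and $\mc E'$ by subbundles, then $\beta(\theta)=\beta({\rm gr}\,\theta)$.
\end{lemma}

\begin{proof}
For a), the two Koszul complexes agree after inverting $\varpi$. Compare each with their termwise intersection, which is a subcomplex of both. Parts b) and c) hold because $[\ :\ ]$ is transitive and is additive in short exact sequences. For c) one uses the induced filtrations on the exterior powers.
\end{proof}

\subsection{The computation}

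\begin{theorem}\label{drinfeld}
If $\inv(D)=1/2n$, then $\Int(g)=\frac12\kappa(P)r(P)$ for every regular semisimple $g\in G_b$ with invariant $P$.
\end{theorem}

\begin{proof}
By Lemma \ref{zero} we may assume that $P$ is small. Let $\Gamma^0\subset\Gamma$ be the kernel of $v\circ\det$. Then $\Int(g)$ is $[2\Z:v(\det\Gamma)]$ times the Euler characteristic of the Koszul homology of $\phi\circ z$ modulo $\Gamma^0$. If $L$ is a field, then $\Gamma^0=1$ and the index is $\kappa(P)$. So we must show that this Euler characteristic is $r(P)/2$ if $L$ is a field, and $0$ otherwise.

\emph{Step 1: the group.} Write $W=\bigoplus W_k$ according to the factors of $L$, and suppose that there is more than one factor. We may replace $\Gamma^0$ by a subgroup of finite index, since Euler characteristics are multiplicative in finite \'etale covers.

We may also assume that $\Gamma^0$ acts on each $W_k$ by powers of $\varpi$. Indeed, the Koszul homology is killed by some $\varpi^M$, so it embeds in the homology of the complex modulo $\varpi^M$. As $S/\Gamma$ is finite, some compact open subgroup $U\subset L^\times$ acts trivially on all $\Lambda/\varpi^{M+1}\Lambda$ with $\Lambda\in S$. It then acts trivially on $X_S$ and $\mc N$ modulo $\varpi^M$. So only the image of $\Gamma^0$ in $L^\times/U$ matters, and this image is commensurable with that of a group of the desired kind.

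After shrinking $\Gamma^0$ once more, $X=\Gamma^0\backslash X_S$ is a proper formal scheme. If $L$ is a field we put $X=X_S$. The bundles $\mc A$, $\mc N$ and the sections $\phi$, $\phi\circ z$ descend to $X$.

\emph{Step 2: comparison with $\mc A$.} Choose a basis $v_1,\ldots,v_n$ of $W$ which is a union of bases of the $W_k$. Let $\sigma$ be the antilinear map which fixes it. Then $z=y\sigma$ with $y\in\prod_k\GL_E(W_k)$, and $v(\det_Ey)=r(P)/2$. Both $y$ and $\sigma$ commute with $\Gamma^0$. Composition with them defines isomorphisms
$$\mc A[1/\varpi]\xrightarrow{\ \theta_y\ }\mc A[1/\varpi]\xrightarrow{\ \theta_\sigma\ }\mc N[1/\varpi]$$
on $X$, which carry $\phi$ to $\phi\circ z$. Since $\phi$ vanishes nowhere, Lemma \ref{BC} gives
$$\chi(\phi\circ z)=\beta(\theta_y)+\beta(\theta_\sigma).$$

Filter $\mc A$ and $\mc N$ by the conditions $\psi(v_1)=\cdots=\psi(v_{j-1})=0$. By the Iwasawa decomposition, every chain is split by a basis with $e_j\in v_j+\sum_{k<j}Ev_k$. So \eqref{split} shows that these are filtrations by subbundles. It also shows that $\psi\mapsto\psi(v_j)$ identifies the two $j$-th graded pieces with the same subsheaf of $\Oh(1)$ on $X_S$. Thus ${\rm gr}\,\theta_\sigma$ is an isomorphism of vector bundles, and $\beta(\theta_\sigma)=0$.

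\emph{Step 3: the linear part.} The map $y\mapsto\beta(\theta_y)$ is a homomorphism $\prod_k\GL_E(W_k)\to\Z$. It is therefore a linear combination of the maps $v(\det y|_{W_k})$. So it suffices to evaluate it on the element $y_j$ which multiplies $v_j$ by $\varpi$ and fixes the other basis vectors.

Let $\mc A_1,\ldots,\mc A_n$ be the graded pieces of $\mc A$ on $X$. By Lemma \ref{BC} c),
$$\beta(\theta_{y_j})=\sum_i(-1)^i\chi(\mc F_i/\varpi\mc F_i),\qquad\mc F_i=\mc A_j^\vee\otimes\textstyle\bigwedge^i\bigl(\bigoplus_{k\neq j}\mc A_k^\vee\bigr).$$
As $X$ is proper and flat, $\chi(\mc F_i/\varpi\mc F_i)$ equals the Euler characteristic of $\mc F_i[1/\varpi]$ over $\breve F$. The $\mc F_i[1/\varpi]$ are the terms of the Koszul complex of the $n-1$ sections $\phi(v_k)$ with $k\neq j$, twisted by a line bundle.

If $L$ is a field, the generic fiber of $X$ is $\PP^{n-1}$, and these sections cut out one reduced point. Hence $\beta(\theta_{y_j})=1$, and $\beta(\theta_y)=v(\det_Ey)=r(P)/2$.

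If $L$ is not a field, the $v_k$ with $k\neq j$ include a basis of some summand $W_m$. On the chart of a chain $(\Lambda_i)$, consider $\Lambda=(\Lambda_0\cap W_m)+\varpi^2\Lambda_0$. It lies in $S$ and is not contained in $\varpi\Lambda_0$, so $\mc L_\Lambda\supset\varpi\mc L_0$ by \eqref{chart}. By Nakayama's lemma, $\phi(\Lambda_0\cap W_m)$ generates $\mc L_\Lambda$. So the Koszul complex is exact after inverting $\varpi$, and $\beta(\theta_{y_j})=0$.
\end{proof}

\begin{cor}\label{ATdrinfeld}
If $\inv(D)=1/2n$, then $\dOrb(\gamma,f^{DL})=2\Int(\gamma)\log q$ for all regular semisimple $\gamma\in G'$.
\end{cor}

\begin{proof}
By \eqref{orbDL}, the left side is $\kappa(P)r(P)\log q$ if $r(P)$ is even, and $0$ if it is odd. An irreducible $P$ comes from $\GL_F(W)$ exactly when $(E\otimes L/L,T)$ is split, that is, when $r(P)$ is even. Now apply Theorem \ref{drinfeld}.
\end{proof}

\section{The Hasse Invariant $(n+1)/2n$}

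In this section $n$ is even and $\inv(D)=(n+1)/2n$. The cycle $\mc M_C$ is still a disjoint union of copies of $\Omega_E$, with $H_b=\GL_E(W)$, but no explicit description of $\mc M_D$ is available. We show that this change of ambient space changes the intersection number only by an orbital integral.

Now $G_b=\GL_n(B)$, where $B=E\oplus Ej$ is the quaternion division algebra and $j^2=\varpi$. For $g=1+z$ we write $z=yj$ with $y\in M_n(E)$. We put $z_0=y\sigma$, where $\sigma$ is conjugation on $W=E^n$. Thus $z^2=\varpi z_0^2$.

We use two facts from \cite[Chapters 2 and 5]{RZ}. First, $G_b$ acts properly on $\mc M_D$, and every quasicompact closed subscheme is fixed pointwise by an open subgroup. Second, the period map from the generic fiber of $\mc M_D$ to the projective space of linear forms on $B^n\otimes_E\breve F$ is \'etale and $G_b$-equivariant. On each copy of $\Omega_E$ it sends $\phi$ to the form which is $\phi$ on $W$ and zero on $Wj$.

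Let $\mc N'$ be the normal bundle of $\mc M_C$ in $\mc M_D$. Let $\mathrm{Irr}$ be the set of irreducible components of the special fiber of $\mc M_C$.

\subsection{The intersection near $g=1$}

\begin{lemma}\label{linear}
If $g\notin H_b$, then $\mc M_C\cap g\mc M_C$ has empty generic fiber. Moreover, there is an $H_b$-equivariant identification $\mc N[1/\varpi]=\mc N'[1/\varpi]$ with the following property. If $Y\in\mathrm{Irr}$ and $z$ is sufficiently close to $0$, then near $Y$ the scheme $\mc M_C\cap(1+z)\mc M_C$ is the zero scheme of the section $\phi\circ z_0$ of $\mc N'$.
\end{lemma}

\begin{proof}
At a point $\phi$ of the generic fiber of the intersection, $\phi\circ g$ vanishes on $Wj$. So $\phi$ vanishes on $g_-(Wj)\subset W$. Since $\phi$ is injective on $W$, this forces $g_-=0$.

Linear forms $\psi$ on $Wj$ are the same as antilinear forms on $W$. So the period map identifies $\mc N'[1/\varpi]$ with $\mc N[1/\varpi]$. We have $\phi(z(ej))=\varpi\phi(z_0e)$, and we rescale the identification so that $\phi\circ z$ corresponds to $\phi\circ z_0$.

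Cover $Y$ by finitely many affine opens $U\subset\mc M_C$ on which $\mc N$ is trivial and which are cut out in $\mc M_D$ by equations $t=(t_1,\ldots,t_n)$. The period map is \'etale, so it has a section over a tube
$$\{\phi+\psi:\ \phi\in U^{\rm rig},\ |\psi|\leq\epsilon\}$$
extending the inclusion of $U^{\rm rig}$. On this tube $t$ is a convergent power series in $\psi$ without constant term. Its linear term $A\psi$ is the identification of normal bundles above.

For $z$ close to $0$, continuity of the action shows that $(1+z)^{-1}$ is given on $U^{\rm rig}$ by this section at $\psi=\phi\circ z$. After shrinking $z$ further, we get $t\circ(1+z)^{-1}=(1+\varpi A')A\psi$ for a matrix $A'$ over $\Oh(U)$. So $t\circ(1+z)^{-1}$ and $A\psi$ generate the same ideal.
\end{proof}

\subsection{Local terms}

Let $Z$ be a closed subscheme of an admissible blowup of $\mc M_C$, locally killed by a power of $\varpi$. Let $\mc E$ be a bundle of rank $n$ on $Z_{\rm red}$. Blow up further so that $Z$ is a Cartier divisor, with cycle $\sum m_QQ$. For $Y\in\mathrm{Irr}$ put
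$$I_Y(Z,\mc E)=\sum_{Q\text{ mapping into }Y}\frac{m_Q}{k_Q}\,\deg c_{n-1}\bigl((\mc E-\Oh(Z))|_Q\bigr),$$
where $k_Q$ is the number of members of $\mathrm{Irr}$ into which $Q$ maps. By the projection formula, this does not depend on the blowup. It depends only on $Z$ and $\mc E$ over a neighborhood of $Y$.

Suppose that the data are $\Gamma$-equivariant and $\Gamma\backslash Z$ is proper. Then the sum of $I_Y(Z,\mc E)$ over $\Gamma\backslash\mathrm{Irr}$ is the degree of $c(\mc E)\cap s(Z)$, where $s(Z)$ is the Segre class. By the excess intersection formula and Riemann-Roch \cite[\S\S6.1, 14.1, 18.3, 20.1]{Fulton}, this degree is $\chi(t)$ when $Z$ is the zero scheme of a section $t$ of $\mc E$. It is $\Int(g)$ when $Z=\mc M_C\cap g\mc M_C$ and $\mc E$ is the normal bundle of $g\mc M_C$.

\begin{proposition}\label{compare}
There is $f\in C_c^\infty(G_b)$ such that, for all regular semisimple $g\in G_b$ with invariant $P$,
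$$\Int(g)=\tfrac12\kappa(P)\max(r(P)-n,0)+\Orb(g,f).$$
\end{proposition}

\begin{proof}
Call a function of $g$ \emph{negligible} if it has the form $\sum_{Y\in\Gamma\backslash\mathrm{Irr}}\varphi(Y,g)$, where $\varphi(Y,\cdot)\in C_c^\infty(G_b/H_b)$ and $\varphi(hY,hg)=\varphi(Y,g)$ for $h\in H_b$. The group $H_b$ has $n$ orbits on $\mathrm{Irr}$, with compact open stabilizers. So a negligible function is an orbital integral on $G_b$. Note also that distinct components in one orbit are disjoint, and that $z$ is a coordinate on an open subset of $G_b/H_b$.

Consider the section $\phi\circ z_0$ of $\mc N$ in a neighborhood of the locus \eqref{locus} for $z_0$. This locus is empty unless $z_0$ is topologically nilpotent. By Lemma \ref{zero} and Theorem \ref{drinfeld}, the Euler characteristic of the section modulo $\Gamma$ is
$$\chi_\emptyset=\tfrac12\kappa(P)\max(r(P)-n,0).$$
We pass from $\chi_\emptyset$ to $\Int(g)$ by way of a bundle which equals $\mc N'$ where $z_0$ is very small and equals $\mc N$ where it is not.

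By equivariance, there is an integer $c_0$ with $\varpi^{c_0}\mc N\subset\mc N'\subset\varpi^{-c_0}\mc N$. For $\Sigma\subset\mathrm{Irr}$, put $\mc J_\Sigma=\Oh(-c_0\sum_{Y\in\Sigma}Y)$. The sheaf
$$\mc J_\Sigma\,\mc N^\vee+\mc J_{\mathrm{Irr}\setminus\Sigma}\,\mc N'^\vee$$
becomes locally free modulo torsion on the blowup of its $n$-th Fitting ideal. Let $\mc N_\Sigma$ be the dual bundle. The special fiber of $\mc M_C$ is reduced. So $\mc N_\Sigma=\mc N$ away from the components in $\Sigma$, and $\mc N_\Sigma=\mc N'$ away from the remaining components.

Fix $c>c_0+1$. Let $\Sigma(z)$ consist of the components $Y_\Lambda$, in all copies of $\Omega_E$, with $z_0\Lambda\subset\varpi^c\Lambda$. Near such a component $\phi\circ z_0\in\varpi^{c-1}\mc N$. Hence for every $\Gamma$-stable $\Sigma\subset\Sigma(z)$, we may regard $\phi\circ z_0$ as a section of $\mc N_\Sigma$, without changing its set of zeros. Let $\chi_\Sigma$ be its Euler characteristic modulo $\Gamma$. As usual, we compute it on the quotient by a sufficiently small subgroup of finite index, and divide by the index.

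\emph{The function $\chi_{\Sigma(z)}-\chi_\emptyset$ is negligible.} Order the $n$ orbits of $H_b$ on $\mathrm{Irr}$. Build up $\Sigma(z)$ by adding one $\Gamma$-orbit at a time, respecting this order. Adding the orbit of $Y$ changes the bundle only over that orbit. By Lemma \ref{BC} a), applied on a common blowup, it changes the Euler characteristic by a number which is independent of the section. This number depends only on $Y$ and on which of the components meeting $Y$ were added earlier. Call it $\varphi(Y,g)$, and put $\varphi(Y,g)=0$ if $Y\notin\Sigma(z)$. This function is equivariant, locally constant and compactly supported.

\emph{The function $\Int(g)-\chi_{\Sigma(z)}$ is negligible.} Write both numbers as sums of local terms $I_Y$, and let $\varphi(Y,g)$ be the difference of the two terms. They are defined for all $g\notin H_b$, regular semisimple or not, since both subschemes have empty generic fiber. The second term is taken to be $0$ unless $g\in(1+z)H_b$ with $z_0$ topologically nilpotent.

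Both terms are locally constant in $g\notin H_b$. Indeed, an ideal which contains a power of $\varpi$ is unchanged by a small change of its generators, and the bundles on the reduced subschemes are locally constant too. Both terms vanish outside a compact subset of $G_b/H_b$. For the first this follows from properness of the action. The second vanishes at $Y_\Lambda$ unless $z_0\Lambda\subset\Lambda$.

Finally, let $z$ be close to $0$. Then $\mc N_{\Sigma(z)}=\mc N'$ near $Y$, and the two subschemes agree there by Lemma \ref{linear}. The two bundles also agree on the reduced subscheme near $Y$, because $1+z$ acts trivially on its first infinitesimal neighborhood in $\mc M_D$. So $\varphi(Y,1+z)=0$, and $\varphi(Y,\cdot)$ extends by zero to an element of $C_c^\infty(G_b/H_b)$.
\end{proof}

\begin{theorem}\label{ATsecond}
Let $n$ be even and $\inv(D)=(n+1)/2n$. There is $f'_1\in C_c^\infty(G')$ such that
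$$\dOrb(\gamma,f^{DL})+\Orb(\gamma,f'_1)\log q=2\Int(\gamma)\log q$$
for all regular semisimple $\gamma$. Consequently \textup{(AT)} holds for $D$.
\end{theorem}

\begin{proof}
As $n$ is even, every field of degree $n$ over $F$ splits $B$. So an irreducible $P$ comes from $G_b$ exactly when $r(P)$ is even. By Proposition \ref{compare} and \eqref{orbDL},
$$2\Int(\gamma)-\frac{\dOrb(\gamma,f^{DL})}{\log q}=2\Orb(g,f)-\frac{1+(-1)^{r(P)}}2\,\kappa(P)\min(r(P),n),$$
where $\Orb(g,f)$ is read as $0$ if no $g$ matches $\gamma$. The first term on the right is an orbital integral on $G'$, by C. Zhang's theorem \cite{Zhang} that every test function on $\GL_n(B)$ has a transfer. So is the second: in \eqref{fDL}, change the minus sign to a plus sign and multiply by $\min(v(\det w(x)),n)$. This gives $f_1'$.

Let $h={\rm diag}(\varpi^{-1},1,\ldots,1)$ and $f'_2(x)=f_1'(hx)$. Then $\Orb(\gamma,f'_2,s)=q^s\Orb(\gamma,f_1',s)$. So $f'=f^{DL}+f_2'-f_1'$ satisfies (AT).
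\end{proof}

\section{Characteristic Functions of Parahoric Subgroups}

\subsection{Parabolic descent}

Write $V=F^{2n}=V_+\oplus V_-$, so that $H'$ is the stabilizer of the grading. A parahoric subgroup $K'$ is \emph{compatible with $H'$} if it is the stabilizer of a chain of graded lattices
$$\Lambda_0\supset\Lambda_1\supset\cdots\supset\Lambda_N=\varpi\Lambda_0.$$
The \emph{type} of the chain is the sequence $\tau=((a_i,b_i))_{1\leq i\leq N}$ of graded dimensions of the steps $\Lambda_{i-1}/\Lambda_i$. We allow empty steps. We call $\tau$ \emph{pure} if $a_ib_i=0$ for all $i$. We abbreviate the steps $(1,0)$ and $(0,1)$ to $+$ and $-$. When $D$ is a division algebra, the Iwahori subgroup defining $f_D'$ has the alternating type $(+-)^n$.

In this section all invariants are small. If $\gamma=1+z$ carries one graded lattice onto another, then the two are equal and $z$-stable, because $z$ is odd and $\det\gamma$ is a unit. Let $j(\Lambda)$ be the length of $\Lambda_-/z\Lambda_+$, and put
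$$O_\tau(P,u)=\sum u^{j(\Lambda_0)},\qquad O_\tau(P)=O_\tau(P,-1).$$
The sum is over $\Gamma$-orbits of $z$-stable graded chains of type $\tau$. If $f'$ is a nonzero multiple of an $H'\times H'$-translate of $1_{K'}$, then
\begin{equation}\label{lattice}
\Orb(\gamma,f',s)=c\,q^{(r(P)+c')s}\,O_\tau(P,-q^{-2s})
\end{equation}
for constants $c\neq0$ and $c'$. The following is a lattice form of Guo's parabolic descent \cite[Proposition 2.1]{Guo}. Li and Mihatsch use such a reduction for $n=2$.

\begin{lemma}\label{descent}
Suppose that $P=P'P''$. Then
$$O_\tau(P,u)=|\Res(P',P'')|^{-1}\sum_{\tau=\tau'+\tau''}q^{e(\tau',\tau'')}\,O_{\tau'}(P',u)\,O_{\tau''}(P'',u),$$
where $\sum a_i'=\sum b_i'=\deg P'$ and $e(\tau',\tau'')=\sum_{i<k}(a'_i-b'_i)(a''_k-b''_k)$.
\end{lemma}

\begin{proof}
Write $V=V'\oplus V''$ and $z=z'\oplus z''$. A graded chain in $V$ has the form $\Lambda'_i+(1+X)\Lambda''_i$, where $\Lambda'_\bullet$ and $\Lambda''_\bullet$ are graded chains and $X:V''\to V'$ is even. The map $X$ is unique modulo the lattice $M_{\rm ev}$ of even maps of chains. The chain is $z$-stable exactly when $\Lambda'_\bullet$ and $\Lambda''_\bullet$ are stable and $z'X-Xz''$ lies in the lattice $M_{\rm odd}$ of odd maps of chains.

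Choose graded bases of $\Lambda_0'$ and $\Lambda_0''$ which split the chains. In these coordinates, $X\mapsto z'X-Xz''$ has determinant $\pm\Res(P',P'')$. So there are $|\Res(P',P'')|^{-1}{\rm vol}(M_{\rm odd})/{\rm vol}(M_{\rm ev})$ choices of $X$. A matrix entry from step $k$ of $\Lambda''_\bullet$ to step $i$ of $\Lambda'_\bullet$ is required to be divisible by $\varpi$ exactly when $i<k$. Hence the ratio of volumes is $q^{e(\tau',\tau'')}$. Finally, $j(\Lambda_0)=j(\Lambda_0')+j(\Lambda_0'')$.
\end{proof}

We combine this with three elementary facts.

1) If $P=T-x$ and $v(x)=r$, then $j$ identifies the stable graded lattices modulo $\Gamma$ with $\{0,\ldots,r\}$. Thus
\begin{equation}\label{rankone}
O_{+-}(P,u)=\sum_{j=0}^{r-1}u^j,\quad O_{-+}(P,u)=\sum_{j=1}^{r}u^j,\quad O_{((1,1))}(P,u)=\sum_{j=0}^ru^j.
\end{equation}

2) If $P$ is Eisenstein of degree $m$, then $z$ is a uniformizer of a totally ramified field of degree $2m$. The stable lattices form a single chain $z^i\Lambda$. So for pure $\tau$, ignoring empty steps, $O_\tau(P)$ is $1$ if $\tau=(+-)^m$, is $-1$ if $\tau=(-+)^m$, and is $0$ otherwise.

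3) Rotating $\tau$ cyclically changes $O_\tau(P)$ only by a sign. Merging two adjacent pure steps of the same sign divides it by a $q$-binomial coefficient, since $z$ acts as zero on the merged step.

\subsection{Two nonvanishing computations}

\begin{lemma}\label{2222}
Let $\tau=((2,0),(0,2),(2,0),(0,2))$, and let $P$ be a product of four distinct linear Eisenstein polynomials. Then $O_\tau(P)\neq0$.
\end{lemma}

\begin{proof}
For a product $P$ of distinct linear Eisenstein polynomials $T-x_i$, and the type $((a,0),(0,b),(c,0),(0,d))$, write $[abcd]$ for $O_\tau(P)\prod_{i<k}|x_i-x_k|$. Put $t=q^{-1}$. Lemma \ref{descent} gives
\begin{align*}
[a,b,c,d]={}&t^{b-1}[a-1,b-1,c,d]+t^{a-1}[a-1,b,c,d-1]\\
&-t^{c-1}[a,b-1,c-1,d]+t^{d-1}[a,b,c-1,d-1],
\end{align*}
where $[0000]=1$ and terms with a negative entry are $0$. In degree $2$ we find
\begin{gather*}
[2200]=[2002]=[0220]=[0022]=t,\qquad[1111]=0,\\
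[2101]=[1012]=-[1210]=-[0121]=1+t.
\end{gather*}
In degree $3$ we find
$$[1122]=[1221]=-[2112]=[2211]=-(1+t+t^2).$$
Hence $[2222]=-4t(1+t+t^2)$.
\end{proof}

\begin{lemma}\label{alternating}
Let $m\geq3$. Let $P$ be a product of three distinct Eisenstein polynomials, of degrees $1$, $1$ and $m-2$. Then $O_{(+-)^m}(P)<0$.
\end{lemma}

\begin{proof}
Let $P'$ be the product of the two factors of degree $1$. The values in degree $2$ above, together with fact 3), show that $O_{\tau'}(P')$ is zero for $\tau'={+}{-}{+}{-}$ and ${-}{+}{-}{+}$. It is positive for ${+}{+}{-}{-}$, and negative for ${+}{-}{-}{+}$ and ${-}{+}{+}{-}$.

In Lemma \ref{descent}, $\tau'$ consists of four letters of the word $(+-)^m$. By fact 2), the complementary word $\tau''$ contributes only if it alternates. Between two consecutive letters of $\tau''$ there is then an even number of letters of $\tau'$. So $\sum_{i<k}(a_i'-b_i')$ is the same at all letters $k$ of $\tau''$, and $e(\tau',\tau'')=0$.

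If $\tau''$ begins with $+$, it contributes $1$, and $\tau'$ consists of two pairs, each of which is $+-$ or $-+$. If $\tau''$ begins with $-$, it contributes $-1$, and $\tau'$ is ${+}{+}{-}{-}$ or ${+}{-}{+}{-}$. In both cases the term is $\leq0$. It is nonzero when $\tau'$ consists of the letters in positions $1,2,4,5$.
\end{proof}

\subsection{Failure of the parahoric test function}

\begin{theorem}\label{FLfails}
Suppose that $\ell\geq3$ and that $D$ is not a division algebra of degree $4$. Let $K'$ be any parahoric subgroup compatible with $H'$. Then no multiple of an $H'\times H'$-translate of $1_{K'}$ is a transfer of $f_D$.
\end{theorem}

\begin{proof}
Suppose otherwise, and let $\tau$ be the type of $K'$. The multiple is nonzero, since $f_D$ has nonzero orbital integrals. By \eqref{lattice}, every small $P$ with $O_\tau(P)\neq0$ is the invariant of an element $g\in\Oh_D^\times$. This has two consequences.

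(i) Every irreducible factor of $P$ has degree $m$ with $\ell\mid2m$. Indeed, the corresponding idempotent of $L\subset D$ cuts out an algebra of degree $2m$ which is Brauer equivalent to $D$. In particular, $P$ has no linear factor.

(ii) If $\ell$ is even, the roots of $P$ have valuation at least $2/\ell$. To see this, let $\mf r$ be the radical of $\Oh_D$. The centralizer of $\FF_{q^2}$ in the matrix algebra $\Oh_D/\mf r$ over $\FF_{q^\ell}$ is a semisimple quotient of the maximal order $\Oh_C$, so it is simple. Thus $\FF_{q^2}$ is central, and the antilinear elements of $\Oh_D$ lie in $\mf r$. Hence $z\in\mf r$ and $z^\ell\in\varpi\Oh_D$.

We next define an operation on nonempty pure types $\rho$. By fact 3), we may rotate and merge so that $\rho$ has $2m$ nonempty steps with alternating signs. Let $\rho^\flat$ be obtained by lowering the dimension of each step by one. Let $P'$ be Eisenstein of degree $m$. By fact 2), only one term survives in Lemma \ref{descent}. So for all $P''$ prime to $P'$,
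\begin{equation}\label{flat}
O_\rho(P'P'')\neq0\iff O_{\rho^\flat}(P'')\neq0.
\end{equation}
By induction, $O_\rho$ is not identically zero.

Suppose that $\tau$ is not pure. Put $k_i=\min(a_i,b_i)$. Let $P'$ be a product of $\sum k_i>0$ distinct linear factors whose roots have valuation $2$. By \eqref{rankone} and Lemma \ref{descent}, $O_{\tau'}(P')$ is positive if $a_i'=b_i'$ for all $i$, and is zero otherwise. So only $\tau'=((k_i,k_i))_i$ contributes to $O_\tau(P'P'')$. The type $\tau-\tau'$ is pure. Hence $O_\tau(P'P'')\neq0$ for a suitable product $P''$ of Eisenstein polynomials, contradicting (i).

So $\tau$ is pure. Let $\tau_1=\tau$ and $\tau_{i+1}=\tau_i^\flat$, and let $\tau_k$ be the last nonempty type in this sequence. Let $2m_i$ be the number of steps of $\tau_i$ after merging. Up to rotation, $\tau_k=(+-)^{m_k}$. By \eqref{flat}, $O_\tau$ is nonzero on a product of Eisenstein polynomials of degrees $m_1,\ldots,m_k$. By (i), every $m_i$ is at least $2$.

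If $m_k\geq3$, then Lemma \ref{alternating} and \eqref{flat} produce a linear factor, contradicting (i). So $m_k=2$. Then (i) gives $\ell=4$, and (ii) gives $m_i=2$ for all $i$. If $k\geq2$, then $\tau_{k-1}$ is the type in Lemma \ref{2222} up to rotation, and we again obtain a linear factor. So $k=1$ and $n=2$, which is the excluded case.
\end{proof}

\begin{theorem}\label{ATfails}
Let $n\geq3$, and let $D$ be a division algebra of invariant $1/2n$ or $(n+1)/2n$. Then \textup{(Explicit AT)} is false for $D$.
\end{theorem}

\begin{proof}
The function $\dOrb(\gamma,f^{DL})$ vanishes when $P$ is reducible. So by Corollary \ref{ATdrinfeld} and Theorem \ref{ATsecond}, the conjecture would give $f'\in C_c^\infty(G')$ with
\begin{equation}\label{absurd}
\dOrb(\gamma,f_D')=\Orb(\gamma,f')
\end{equation}
for all reducible $P$. Fix a product $R$ of distinct Eisenstein polynomials of degrees $1$ and $n-2$. Take $P=(T-x)R$, with $v(x)$ even and tending to infinity.

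By Lemma \ref{descent} and \eqref{rankone},
$$O_{(+-)^n}((T-x)R,u)=|R(x)|^{-1}A(u)\,(1+u+\cdots+u^{v(x)-1})$$
whenever $v(x)\geq1$ and $R(x)\neq0$, for a polynomial $A$ independent of $x$. Lemma \ref{alternating}, which treats $v(x)=1$, shows that $A(-1)\neq0$. So by \eqref{lattice}, for large even $v(x)$ the left side of \eqref{absurd} is a nonzero constant times $v(x)$.

The right side is bounded. Indeed, the Iwasawa decomposition of $H'$ and the change of variables in Lemma \ref{descent} apply to any test function. They express $|R(x)|\Orb(\gamma,f')$ as an orbital integral of a fixed test function on $\GL_2(F)\times\GL_{2n-2}(F)$. With $R$ fixed, this has the form
$$\int_{F^\times}\varphi(a,x/a)\,\eta(a)\,d^\times a,\qquad\varphi\in C_c^\infty(F^2).$$
It is bounded as $x\to0$, because $\varphi$ is constant near the origin and $\eta$ is nontrivial. This contradicts \eqref{absurd}.
\end{proof}

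\begin{Remark}
For $n=2$ and split small $P$, Lemma \ref{descent} gives
$$O_{+-+-}(P,u)=2q(1+u)\,O_{((2,0),(0,2))}(P,u).$$
This vanishes at $u=-1$, as (FL) requires. Its derivative in $s$ is $4q\log q$ times the orbital integral for the parahoric subgroup with two blocks of size $2$. Since $\Int(g)=0$ for such $P$ by Theorem \ref{drinfeld}, a correction term has to cancel this derivative. This agrees with the coefficient $-4q\log q$ found in \cite[Theorem 1.6]{LM} for the invariant $1/4$.
\end{Remark}

\end{document}
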